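\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ez}{\mathbf{e}_3}

\title[Stable non-radial vortices]{Stable non-radial vortices for the easy-plane Landau-Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study static vortices of the easy-plane Landau-Lifshitz equation in $\R^2$. We prove that in degree $\pm1$ the renormalized energy has a minimizer for every half-integer topological charge. Since a radial vortex of degree $\pm1$ has charge $\pm\frac12$, this gives infinitely many stable non-radial solutions. Hence the classification theorems for degree-one solutions and for stable solutions of the Ginzburg-Landau equation both fail for the ferromagnet. In all other degrees there is no nonconstant minimizer. Nevertheless, every nonzero degree contains infinitely many geometrically distinct non-radial solutions, all with the same potential energy.
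\end{abstract}

\maketitle

\section{Introduction}

The Landau-Lifshitz (LL) equation describes the magnetization of a ferromagnet. For a planar material with easy-plane anisotropy, its static solutions are the maps $u=(u_1,u_2,u_3):\R^2\to\Sp^2$ satisfying
\begin{equation}\label{LL}
-\Delta u=\left(|\nabla u|^2+u_3^2\right)u-u_3\ez,\qquad \ez=(0,0,1).
\end{equation}
Throughout the paper we write $x=x_1+ix_2=re^{i\theta}$ and $u=(u',u_3)$, where $u'=u_1+iu_2$. The rotation about the vertical axis is $R_\alpha u=(e^{i\alpha}u',u_3)$. The energy density of \eqref{LL} and the density of topological charge are
$$
e(u)=\frac12|\nabla u|^2+\frac12u_3^2,\qquad J(u)=u\cdot(\partial_1u\times\partial_2u).
$$
If $u_3\to0$ at infinity, the winding number $d$ of $u'$ on large circles is called the degree of $u$. For every $d\neq0$ there are radial vortex solutions, or merons,
$$
u=\left(\sin\Theta_d(r)\,e^{id\theta},\ \pm\cos\Theta_d(r)\right),\qquad \Theta_d(0)=0,\quad \Theta_d(\infty)=\frac\pi2 ;
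$$
see \cite{HL01,KP07}. More generally, we call $u$ \emph{radial} if there are $c\in\R^2$ and $n\in\Z$ such that $u(c+e^{i\alpha}x)=R_{n\alpha}u(c+x)$ for all $\alpha$ and $x$.

Eq.~\eqref{LL} is the sphere-valued counterpart of the Ginzburg-Landau (GL) equation
\begin{equation}\label{GL}
-\Delta\psi=\psi(1-|\psi|^2),\qquad \psi:\R^2\to\mathbb C .
\end{equation}
Solutions of \eqref{GL} with finite potential energy satisfy $\int(1-|\psi|^2)^2=2\pi d^2$, by Brezis-Merle-Rivi\`ere \cite{BMR94}. Mironescu \cite{M96} proved that those of degree $\pm1$ are radial. Recently Liu-Zhao \cite{LZ26} proved that the only nonconstant stable solutions with $|\psi|\to1$ are the radial vortices of degree $\pm1$. Whether radial symmetry holds in all degrees was Open Problem 2.4 of Brezis \cite{B23}. It was answered by Chen-Liu-Wei-Yang \cite{CLWY26}, who found a non-radial solution of degree $8$ or $9$.

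The vortex theory of \eqref{LL} was developed by Andr\'e-Shafrir \cite{AS99} and Hang-Lin \cite{HL01,HL02}, and for energy minimizers it runs parallel to that of \eqref{GL}. In particular, under suitable assumptions at infinity, Hang-Lin obtained the quantization $\int u_3^2=\pi d^2$ and the radial symmetry of locally minimizing vortices. This leaves the symmetry problem for the ferromagnet: must a solution of nonzero degree with $\int u_3^2<\infty$ be radial, at least when its degree is $\pm1$ or when it is stable? To our knowledge this has not been decided in any degree. The known non-radial configurations, such as the vortex pairs of \cite{KP07,LW10} and the waves of \cite{JLW26}, are not static.

A related question is which topological classes contain a static soliton. Besides its degree, a configuration has the charge $Q=\frac1{4\pi}\int J(u)$, which in degree $\pm1$ can be any half-integer. Because of bubbling, such charges have to be allowed in the vortex dynamics of Kurzke-Melcher-Moser-Spirn \cite{KMMS14}. The radial vortices only realize $Q=\pm\frac12$, and Derrick's scaling argument suggests that any additional charge should collapse to a point. Existence theorems for planar solitons usually prevent this by adding a Skyrme term or a Dzyaloshinskii-Moriya term to the energy; see \cite{LY04,Me14}. We shall see that in the presence of a vortex no such term is needed.

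To state our results, let us introduce the energy space. For $d\in\Z$ and $u\in H^1_{\rm loc}(\R^2;\Sp^2)$, set
$$
v=R_{-d\theta}u,\qquad D(u)=\int_{B_1}|\nabla u|^2+\int_{|x|>1}|\nabla v|^2+\int_{\R^2}u_3^2,\qquad X_d=\{u: D(u)<\infty\}.
$$
We show in Section \ref{section2} that for $u\in X_d$ the renormalized energy and the charge
$$
\E(u)=\lim_{R\to\infty}\left(\int_{B_R}e(u)-\pi d^2\log R\right),\qquad Q(u)=\frac1{4\pi}\lim_{R\to\infty}\int_{B_R}J(u)
$$
are well defined, and that $Q(u)\in\frac d2+\Z$. For $q\in\frac d2+\Z$ let
$$
m_d(q)=\inf\{\E(u): u\in X_d,\ Q(u)=q\}.
$$
By a \emph{vortex solution of degree $d$} we mean a smooth solution $u\in X_d$ of \eqref{LL}. By Lemma \ref{critical}, such a solution does have degree $d$, and
\begin{equation}\label{quant}
|u_3|+|\nabla u|\to0\quad\text{as }|x|\to\infty,\qquad \int_{\R^2}u_3^2=\pi d^2 .
\end{equation}
It is called \emph{stable} if
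\begin{equation}\label{stable}
\int_{\R^2}\left[|\nabla\xi|^2+\xi_3^2-\left(|\nabla u|^2+u_3^2\right)|\xi|^2\right]\geq0
\end{equation}
for all $\xi\in C_c^\infty(\R^2;\R^3)$ with $\xi\cdot u=0$.

Our main result determines all the classes which contain a minimizer.

\begin{theorem}\label{thm1}
Let $d\in\Z$ and $q\in\frac d2+\Z$.
\begin{enumerate}
\item If $d=\pm1$, then $m_d(q)$ is finite and attained. Every minimizer is a stable vortex solution, and it is non-radial when $|q|\geq\frac32$.
\item If $d=0$, then $m_0(q)$ is attained only for $q=0$, and only by constants.
\item If $|d|\geq2$, then $m_d(q)=-\infty$.
\end{enumerate}
In particular, \eqref{LL} has infinitely many geometrically distinct stable non-radial vortex solutions of degree one.
\end{theorem}

Here two solutions are geometrically distinct if they are not related by an isometry of $\R^2$ and an isometry of $\Sp^2$ preserving the equator. These transformations preserve $|Q|$.

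\begin{remark}[Compactness and strict binding]\label{rem1}
Let $d=\pm1$. The proof shows that every minimizing sequence $u^j$ for $m_d(q)$ has a subsequence which converges, after translations, to a minimizer $u$. More precisely, $u^j\to u$ in $H^1_{\rm loc}$, $u^j_3\to u_3$ in $L^2(\R^2)$ and $\nabla v^j\to\nabla v$ in $L^2(\{|x|>1\})$. It also gives
\begin{equation}\label{binding}
m_d(q)<m_d(q')+4\pi|q-q'|\qquad\text{for all }q'\neq q .
\end{equation}
Thus it is never favorable to let a part of the charge collapse.
\end{remark}

For $|d|\geq2$ the energy is unbounded below because the vortex can split. Splitting is ruled out in the class
$$
X_{d,k}=\left\{u\in X_d:\ u(e^{2\pi i/k}x)=R_{2\pi d/k}\,u(x)\right\}
$$
when $k>2|d|$. This settles the symmetry problem in every degree.

\begin{theorem}[Symmetry breaking in every degree]\label{thm2}
Let $d\neq0$ and $k>2|d|$ be integers. For every $q\in\R$ there is a vortex solution $u\in X_{d,k}$ with $|Q(u)-q|<k$. In particular, every nonzero degree contains infinitely many geometrically distinct non-radial vortex solutions.
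\end{theorem}

\begin{remark}[Loss of compactness]
By Lemma \ref{critical}, a vortex solution of degree $d\neq0$ satisfies $\|\nabla u\|_\infty^2\geq 8|Q(u)|/(3d^2)$. So there is no uniform gradient bound even for the stable solutions of degree one, although all of them have $\int u_3^2=\pi$.
\end{remark}

Let us describe the proof and the plan of the paper. Instead of imposing the constraint $Q=q$, we minimize
\begin{equation}\label{F}
F_q(u)=\E(u)+4\pi|Q(u)-q| .
\end{equation}
If a minimizer had the wrong charge, we could correct the charge by inserting a bubble at a cost strictly below $4\pi$. This scheme comes from the Dirichlet problem for harmonic maps. The insertion is due to Brezis-Coron \cite{BC83} and Jost \cite{J84}. For the relaxed energy and for arbitrary homotopy classes, see Giaquinta-Modica-Sou\v cek \cite{GMS89} and Kuwert \cite{K94}. Our observation is that a vortex at infinity acts like boundary data which admit neither a holomorphic nor an antiholomorphic extension.

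The main difficulty is that the total energy is infinite. The renormalization, carried out in Section \ref{section2}, produces a term without sign which scales like the Dirichlet integral. In Section \ref{section3} we prove that this term is nevertheless weakly continuous. In Section \ref{section4} we prove coercivity, using in degree one the ball construction of Jerrard \cite{Je99} and Sandier \cite{S98}. Section \ref{section5} treats critical points and the insertion of bubbles, and the theorems are proved in Section \ref{section6}.

We finally note that our non-radial solutions with $|Q|>|d|/2$ pass through both poles. We do not address the symmetry of solutions with values in a hemisphere, nor the uniqueness of the minimizers in Theorem \ref{thm1}.

\section{The renormalized energy and the topological charge}\label{section2}

Let $u\in X_d$. Outside $B_1$ we use the coordinates $(t,\theta)$, where $t=\log r\geq0$, and we define
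\begin{gather*}
a(t)=\int_0^{2\pi}(v_1\partial_\theta v_2-v_2\partial_\theta v_1)\,d\theta,\qquad b(t)=\int_0^{2\pi}v_3\,d\theta,\\
h(t)=\int_0^{2\pi}\left(|\partial_\theta v|^2+e^{2t}v_3^2\right)d\theta .
\end{gather*}
Note that $v_3=u_3$, and that for $T\geq0$
\begin{equation}\label{h}
a(t)^2\leq2\pi h(t),\qquad \int_T^\infty h\,dt\leq\int_{|x|>e^T}\left(|\nabla v|^2+v_3^2\right)\leq D(u).
\end{equation}
For almost every $t$ we have $v(t,\cdot)\in H^1(\Sp^1)$ and
$$
\max_\theta v_3^2\leq\frac1{2\pi}\int_0^{2\pi} v_3^2\,d\theta+\int_0^{2\pi}|v_3\,\partial_\theta v_3|\,d\theta\leq e^{-t}h(t).
$$
We call such a $t$ \emph{good} if $h(t)<e^t/4$. In that case $|v_3|<\frac12$ on the circle, and we let $n(t)$ be the winding number of $v'(t,\cdot)$. For all other $t$ we put $n(t)=0$.

\begin{lemma}[Estimates on circles]\label{circle}
For almost every $t\geq0$,
$$
n(t)^2\leq\frac{2}{3\pi}h(t),\qquad |a(t)-2\pi n(t)|\leq6e^{-t/2}h(t),\qquad |a(t)|\leq8h(t).
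$$
\end{lemma}

\begin{proof}
If $t$ is good, write $v'=|v'|e^{i\varphi}$. Then $|\partial_\theta\varphi|^2\leq\frac43|\partial_\theta v|^2$, and the first inequality follows from the Cauchy-Schwarz inequality. Moreover,
$$
|a-2\pi n|=\left|\int_0^{2\pi}v_3^2\,\partial_\theta\varphi\,d\theta\right|\leq\int_0^{2\pi}|v_3||\partial_\theta v|\,d\theta\leq e^{-t}h .
$$
If $h\geq e^t/4$, then $n=0$ and $|a|\leq\sqrt{2\pi h}\leq6e^{-t/2}h$. The third inequality follows from the first two, since $|n|\leq n^2$.
\end{proof}

From $\partial_\theta u=R_{d\theta}(\partial_\theta v+d\,\ez\times v)$ we compute
\begin{equation}\label{pointwise}
\begin{aligned}
|\nabla u|^2&=|\nabla v|^2+\frac{2d}{r^2}(v_1\partial_\theta v_2-v_2\partial_\theta v_1)+\frac{d^2}{r^2}(1-v_3^2),\\
J(u)&=J(v)-\frac dr\,\partial_rv_3 .
\end{aligned}
\end{equation}
By Lemma \ref{circle}, $a\in L^1(0,\infty)$. Also $b\in H^1(0,\infty)$, so that $b(t)\to0$. Hence the limits defining $\E$ and $Q$ exist. For $\sigma\in\{0,\pm1\}$ and $L=e^T\geq1$ we obtain
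\begin{equation}\label{split}
\begin{aligned}
\E(u)+4\pi\sigma Q(u)={}&\int_{B_L}\left[e(u)+\sigma J(u)\right]\\
&+\int_{|x|>L}\left[\frac12|\nabla v|^2+\sigma J(v)+\frac12\Big(1-\frac{d^2}{r^2}\Big)v_3^2\right]\\
&+d\int_T^\infty a\,dt+\sigma d\,b(T)-\pi d^2T .
\end{aligned}
\end{equation}
We shall also use the Bogomol'nyi identity, valid for every $\Sp^2$-valued map:
\begin{equation}\label{bog}
\frac12|\nabla u|^2\pm J(u)=\frac12\left|\partial_1u\mp u\times\partial_2u\right|^2 .
\end{equation}

The space $X_d$ is invariant under translations, because $\nabla(\theta(x+c)-\theta(x))=O(|x|^{-2})$. The functionals $\E\pm4\pi Q$, and hence $\E$ and $Q$, are invariant as well. Indeed, $e\pm J\geq0$ by \eqref{bog}, and $B_{R-|c|}\subset B_R(c)\subset B_{R+|c|}$.

Recall that in two dimensions smooth maps into $\Sp^2$ are strongly dense in $H^1$, by mollification and projection \cite[Section 4]{SU83}. Consequently the degree integral of a map in $H^1(\Sp^2;\Sp^2)$ is an integer. Gluing two large discs along their boundary, we get
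\begin{equation}\label{integer}
Q(\tilde u)-Q(u)\in\Z\quad\text{if }u,\tilde u\in X_d\text{ agree outside a compact set.}
\end{equation}

\begin{lemma}[Approximation]\label{approx}
For every $u\in X_d$ there are smooth maps $u^j$, each equal to $(e^{i(d\theta+\alpha_j)},0)$ outside a compact set for some $\alpha_j\in\R$, such that
$$
u^j\to u\ \text{ in }H^1_{\rm loc},\qquad \E(u^j)\to\E(u),\qquad Q(u^j)\to Q(u).
$$
Moreover, $Q(u)\in\frac d2+\Z$.
\end{lemma}

\begin{proof}
Choose $t_j\to\infty$ with $h(t_j)\to0$, and let $\rho=e^{t_j}$. For large $j$, $t_j$ is good and $n(t_j)=0$. Hence $v(t_j,\cdot)=(e^{i\varphi}\cos\beta,\sin\beta)$ with periodic functions $\varphi,\beta$ satisfying
$$
\int_0^{2\pi}\left(|\partial_\theta\varphi|^2+|\partial_\theta\beta|^2+\rho^2\beta^2\right)d\theta\leq Ch(t_j).
$$
Let $\alpha_j$ be the mean of $\varphi$. We keep $u$ in $B_\rho$. For $r>\rho$ we define $v^j$ by the angles
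$$
(1+\rho-r)_+\,\beta(\theta)\qquad\text{and}\qquad \alpha_j+(2-r/\rho)_+\,(\varphi(\theta)-\alpha_j)
$$
in place of $\beta$ and $\varphi$. Then $\int_{|x|>\rho}(|\nabla v^j|^2+(v^j_3)^2)\leq Ch(t_j)\to0$. By \eqref{split}, \eqref{h} and the bound $|a|\leq8h$, the energy and the charge converge. The new map is smooth for $r>2\rho$. So it can be approximated strongly in $H^1$ by smooth maps which agree with it outside a fixed compact set. This proves the first assertion.

A map $(\sin\Theta(r)e^{i(d\theta+\alpha_j)},\cos\Theta(r))$, with $\Theta=0$ near $0$ and $\Theta=\pi/2$ near infinity, has charge $d/2$. By \eqref{integer}, $Q(u^j)\in\frac d2+\Z$, and the second assertion follows.
\end{proof}

\section{Lower semicontinuity of the relaxed energy}\label{section3}

In this section we show that the term $\int a\,dt$ in \eqref{split} receives no contribution from infinity. The reason is that $n(t)$ can only change across a vortex, and an isolated vortex at distance $e^t$ from the origin would cost an energy of order $t$.

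\begin{lemma}[Uniform decay]\label{tail}
For every $M>0$,
$$
\lim_{T\to\infty}\ \sup\left\{\int_T^\infty|a|\,dt:\ u\in X_d,\ D(u)\leq M\right\}=0 .
$$
\end{lemma}

\begin{proof}
The function $a$ has an absolutely continuous representative, with
\begin{equation}\label{da}
\frac{da}{dt}=2\int_0^{2\pi}(\partial_tv_1\partial_\theta v_2-\partial_\theta v_1\partial_tv_2)\,d\theta,\qquad \int_0^\infty\Big|\frac{da}{dt}\Big|\,dt\leq M .
\end{equation}
The identity is an integration by parts for smooth $\R^2$-valued maps, and it extends to $H^1$ by density. Fix $\eta\in(0,1)$.

\noindent\textbf{Step 1.} We claim that there is $T=T(M,\eta)$ such that, whenever $D(u)\leq M$ and $s\geq T$,
\begin{equation}\label{window}
\int_s^{s+2}|a-2\pi N|\,dt<\eta\qquad\text{for some }N=N(s)\in\Z .
\end{equation}
Otherwise \eqref{window} fails for some maps $u^j$ and some $s_j\to\infty$. The maps $V^j=v^j(s_j+\cdot,\cdot)$ are bounded in $H^1((0,2)\times\Sp^1)$, and $\|V^j_3\|^2_{L^2}\leq Me^{-2s_j}$. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to a map $V$ with values in the equator.

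Let $A^j$ and $A$ be the functions $a$ associated with $V^j$ and $V$. Then $A^j\to A$ in distributions. By \eqref{h} and \eqref{da}, $A^j$ is bounded in $W^{1,1}(0,2)$, so $A^j\to A$ in $L^1(0,2)$. Since $V$ takes values in a circle, $\partial_tV$ and $\partial_\theta V$ are parallel almost everywhere. Thus $A$ is constant, by the identity in \eqref{da}. By Lemma \ref{circle},
$$
\int_0^2\operatorname{dist}(A^j,2\pi\Z)\,dt\leq6Me^{-s_j/2}\to0 ,
$$
so this constant belongs to $2\pi\Z$. This is a contradiction.

\noindent\textbf{Step 2.} The intervals $(s,s+2)$ and $(s+1,s+3)$ share an interval of length one. Hence $2\pi|N(s)-N(s+1)|<2\eta$, that is, $N(s)=N(s+1)$. Since $a\in L^1(0,\infty)$, it follows that $N(s)=0$ for all $s\geq T$.

Therefore every component of $\{t>T:|a(t)|>\pi\}$ has length less than $2$, and the integral of $|a|$ over it is less than $\eta$. If $|a|$ exceeds $3\pi/2$ somewhere in a component, then the variation of $a$ on that component is at least $\pi/2$. By \eqref{da} there are at most $2M/\pi$ such components. Outside them $|a|\leq3\pi/2$, and so
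$$
|a|\leq3\operatorname{dist}(a,2\pi\Z)\leq18e^{-t/2}h .
$$
We conclude that $\int_T^\infty|a|\,dt\leq2M\eta/\pi+18Me^{-T/2}$. Since $\eta$ is arbitrary and $T$ may be increased, the lemma follows.
\end{proof}

\begin{lemma}[Lower semicontinuity]\label{lsc}
Let $u^j\in X_d$ satisfy $\sup_jD(u^j)<\infty$ and $u^j\rightharpoonup u$ in $H^1_{\rm loc}$. Then $u\in X_d$, and
$$
F_q(u)\leq\liminf_{j\to\infty}F_q(u^j)\qquad\text{for every }q\in\R .
$$
If $\E(u^j)\to\E(u)$, then $u^j\to u$ in the sense of Remark \ref{rem1}.
\end{lemma}

\begin{proof}
The functional $D$ is weakly lower semicontinuous, so $u\in X_d$. We use \eqref{split} with $L=|d|+1$. On bounded annuli $v^j\to v$ weakly in $H^1$ and strongly in $L^2$. Hence $b^j(T)\to b(T)$ and $\int_T^{T'}a^j\to\int_T^{T'}a$ for every finite $T'$. By Lemma \ref{tail}, the last line of \eqref{split} converges.

For $\sigma=\pm1$ the first two lines are lower semicontinuous. This follows from \eqref{bog}, since $u^j\times\partial_2u^j\rightharpoonup u\times\partial_2u$ in $L^2_{\rm loc}$, and likewise for $v^j$. So both $\E\pm4\pi Q$ are lower semicontinuous along the sequence, and so is
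$$
F_q=\max\left\{\E+4\pi(Q-q),\ \E-4\pi(Q-q)\right\}.
$$

For $\sigma=0$ the first two lines of \eqref{split} form the square of a Hilbert norm of the weakly convergent sequence $(\nabla u^j|_{B_L},\nabla v^j|_{\{|x|>L\}},u^j_3)$. If $\E(u^j)\to\E(u)$, then these norms converge, and the convergence is strong.
\end{proof}

\section{Coercivity of the renormalized energy}\label{section4}

We first record a consequence of \eqref{split} and \eqref{h}. Suppose that for some $\kappa\in(0,\frac12)$ and $T_0,\Lambda\geq0$,
\begin{equation}\label{cross}
|d|\int_T^\infty|a|\,dt\leq\kappa\int_T^\infty h\,dt+\Lambda\qquad\text{for all }T\geq T_0 .
\end{equation}
Choose $L\geq e^{T_0}$ with $d^2/L^2\leq\frac12-\kappa$. Then
$$
\E(u)\geq\int_{B_L}e(u)+\frac12\Big(\frac12-\kappa\Big)\int_{|x|>L}\left(|\nabla v|^2+v_3^2\right)-\pi d^2\log L-\Lambda .
$$
Since $|\nabla v|\leq|\nabla u|+|d|$ for $1<|x|<L$, we obtain
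\begin{equation}\label{coercive}
\E(u)\geq c\,D(u)-C-\Lambda ,
\end{equation}
where $c,C>0$ depend only on $d,\kappa,T_0$.

\subsection{The symmetric classes}

\begin{lemma}\label{coer-k}
Let $d\neq0$ and $k>2|d|$. There are $c,C>0$ such that $\E\geq cD-C$ on $X_{d,k}$.
\end{lemma}

\begin{proof}
For $u\in X_{d,k}$ the map $v$ is $2\pi/k$-periodic in $\theta$, so $n(t)\in k\Z$. Put $k'=k-\frac12>2|d|$. If $|a(t)|\geq2\pi k'$, then $|a|\leq h/k'$ by \eqref{h}. If $|a(t)|<2\pi k'$, then Lemma \ref{circle} gives
$$
\frac{|a|}{2k}\leq\min\{|a|,\pi\}\leq\operatorname{dist}(a,2\pi k\Z)\leq6e^{-t/2}h .
$$
So $|a|\leq h/k'$ for almost all $t\geq T_0(k)$, and \eqref{cross} holds with $\kappa=|d|/k'$ and $\Lambda=0$.
\end{proof}

\subsection{The degree-one class}

Without symmetry, we first have to locate the vortex. Two intersecting discs lie in one disc whose radius is the sum of their radii. Hence a finite family of closed discs can be covered by disjoint closed discs with the same total radius. We also use the following ball growth theorem \cite[Theorem 4.2]{SS07}.

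Given a finite family $\mathcal B(0)$ of disjoint closed discs with total radius $\rho_0$, there are finite families $\mathcal B(\tau)$, $\tau\geq0$, of disjoint closed discs with total radius $e^\tau\rho_0$, whose unions increase with $\tau$. Except at finitely many merging times, each disc keeps its center and its radius grows in proportion to $e^\tau$.

\begin{lemma}\label{coer-1}
The energy $\E$ is bounded below on $X_1$. For every $M$ there is $M'$ such that each $u\in X_1$ with $\E(u)<M$ has a translate with $D(u(\cdot+c))\leq M'$.
\end{lemma}

\begin{proof}
In Steps 1--3 we assume that $u$ is smooth and equal to $(e^{i(\theta+\alpha)},0)$ outside a compact set.

\noindent\textbf{Step 1.} By the coarea formula and Sard's theorem, there is a regular value $s\in(\frac14,\frac12)$ of $|u_3|$ such that the compact set $K=\{|u_3|\geq s\}$ satisfies
$$
\mathcal H^1(\partial K)\leq C\int_{\R^2}|u_3||\nabla u_3|\leq CG,
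$$
where
$$
G=\frac14\int_{\R^2}u_3^2+\frac12\int_{\R^2\setminus K}|\nabla u_3|^2+\frac12\int_K|\nabla u|^2 .
$$
Let $K_l$ be the finitely many components of $K$, and let $n_l$ be the winding number of $u'$ on the oriented boundary $\partial K_l$. Then $\sum n_l=1$. If $n_l\neq0$, then $u(K_l)$ is one of the two spherical caps $\{\pm u_3\geq s\}$. Each cap has area at least $\pi$, so $\frac12\int_{K_l}|\nabla u|^2\geq\pi$. Hence $G\geq\pi$, and at most $G/\pi$ of the $n_l$ are nonzero.

We cover $K_l$ by a disc of radius $\mathcal H^1(\partial K_l)$ centered at one of its points, and we increase this radius by $2$ if $n_l\neq0$. After merging, we obtain a disjoint family $\mathcal B(0)$ covering $K$, with total radius $\rho_0\leq CG$.

\noindent\textbf{Step 2.} For $B\in\mathcal B(\tau)$, let $\rho_B$ be its radius and $n_B$ the winding number of $u'$ on $\partial B$. Then $n_B=\sum_{K_l\subset B}n_l$ and $\sum_Bn_B=1$. If $n_B\neq0$, then $B$ contains one of the enlarged discs, so $\rho_B\geq2$.

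Outside $K$ we write locally $u'=|u'|e^{i\phi}$ and set
$$
f=\frac12(1-u_3^2)|\nabla\phi|^2+\frac14u_3^2 .
$$
Suppose that $n_B\neq0$, and let $y\leq\frac14$ be the mean of $u_3^2$ on $\partial B$. On this circle $(1-u_3^2)^{-1}\leq1+\frac43u_3^2$. The Cauchy-Schwarz inequality therefore gives
\begin{equation}\label{ring}
\rho_B\int_{\partial B}f\geq\frac{\pi n_B^2}{1+\frac43y}+\frac\pi2\rho_B^2\,y\geq\pi\Big(1-\frac43y\Big)+2\pi y\geq\pi .
\end{equation}

For large $\tau$ the family $\mathcal B(\tau)$ consists of a single disc $B^\tau$, with a fixed center and radius $e^\tau\rho_0$, which contains the support of $u_3$. At every time at least one disc has $n_B\neq0$. Let $S$ be the measure of the set of times at which at least two discs have $n_B\ne0$. The annuli swept out during the growth are disjoint and lie outside $K$, and $d\rho_B=\rho_B\,d\tau$. Integrating \eqref{ring}, we find for large $\tau$
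$$
\int_{B^\tau}e(u)\geq G+\int_{B^\tau\setminus K}f\geq G+\pi\tau+\pi S .
$$
We subtract $\pi\log(e^\tau\rho_0)$ and let $\tau\to\infty$. This yields
\begin{equation}\label{lower}
\E(u)\geq G-\pi\log(CG)+\pi S .
\end{equation}
Hence $\E(u)$ is bounded below by an absolute constant.

\noindent\textbf{Step 3.} Let $\E(u)<M$. By \eqref{lower}, the numbers $G$, $\rho_0$ and $S$ are bounded in terms of $M$. There is $\tau\leq S+1$ at which exactly one disc has $n_B\neq0$, and for this disc $n_B=1$. The total radius $\rho_1=e^\tau\rho_0$ is bounded in terms of $M$. We translate $u$ so that this disc is centered at the origin.

Let $Z$ be the set of $t\geq0$ such that the circle $|x|=e^t$ meets a disc of $\mathcal B(\tau)$. Then $|Z|\leq2\rho_1$. If $t\notin Z$, then $u'$ has winding number one on this circle. Thus $n(t)=0$, and $|a|\leq6e^{-t/2}h$ by Lemma \ref{circle}. If $t\in Z$, we use $|a|\leq\sqrt{2\pi h}\leq\frac14h+2\pi$. Hence \eqref{cross} holds with $\kappa=\frac14$, $T_0=2\log24$ and $\Lambda=4\pi\rho_1$. By \eqref{coercive}, $D(u)\leq M'$ with $M'$ depending only on $M$.

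\noindent\textbf{Step 4.} For a general $u\in X_1$, take $u^j$ from Lemma \ref{approx}. The lower bound for $\E$ passes to the limit. If $\E(u)<M$, then $D(u^j(\cdot+c_j))\leq M'$ for large $j$ and suitable $c_j$.

Suppose that $|c_j|\to\infty$ along a subsequence. Then $\nabla\theta(\cdot-c_j)\to0$ locally uniformly, and we get $\int_{B_R}|\nabla u|^2\leq M'$ for every $R$. This is impossible, because $\E(u)$ and $\int u_3^2$ are finite. So we may assume $c_j\to c$, and then $D(u(\cdot+c))\leq M'$ by lower semicontinuity.
\end{proof}

\section{Vortex solutions and the insertion of bubbles}\label{section5}

We need the following form of H\'elein's regularity theorem \cite{H02}, due to Sharp-Topping \cite[Theorem 1.1]{ST13}. Let $U\in H^1(B_1;\R^3)$ solve $-\Delta U=\Omega\cdot\nabla U+g$, where $\Omega\in L^2$ is antisymmetric and $g\in L^p$ with $1<p<2$. Then $U\in W^{2,p}_{\rm loc}$. If $\|\Omega\|_{L^2}$ is small enough, then
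\begin{equation}\label{ST}
\|U\|_{W^{2,p}(B_{1/2})}\leq C\left(\|g\|_{L^p(B_1)}+\|U\|_{L^1(B_1)}\right).
\end{equation}

\begin{lemma}[Properties of vortex solutions]\label{critical}
Let $u\in X_d$ be a weak solution of \eqref{LL}. Then $u$ is smooth, has degree $d$, and satisfies \eqref{quant}. If $d\neq0$, then
$$
\|\nabla u\|_\infty^2\geq\frac{8|Q(u)|}{3d^2},
$$
and $Q(u)=\pm d/2$ whenever $u$ is radial or omits one of the poles.
\end{lemma}

\begin{proof}
Eq.~\eqref{LL} has the above form with $\Omega_{ij}=u_i\nabla u_j-u_j\nabla u_i$ and $|g|\leq|u_3|$. Taking $p=\frac32$ gives $\nabla u\in L^6_{\rm loc}$. Then $u\in W^{2,3}_{\rm loc}$, and $u$ is smooth by Schauder theory.

Since $D(u)<\infty$, we have $\int_{B_1(x)}e(u)\to0$ as $|x|\to\infty$. Applying \eqref{ST} to $u$ minus its mean on $B_1(x)$, we find $\|\nabla u\|_{L^6(B_{1/2}(x))}\to0$. So $\|\Delta u\|_{L^3(B_{1/2}(x))}\to0$. Interior estimates now give $\nabla u(x)\to0$, and hence $u_3(x)\to0$.

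Choose $t_j\to\infty$ such that $h(t_j)+\int_0^{2\pi}|\partial_tv(t_j,\theta)|^2d\theta\to0$. For large $j$, $t_j$ is good and $n(t_j)=0$, so $u$ has degree $d$. Multiplying \eqref{LL} by $x\cdot\nabla u$ gives the Pohozaev identity
$$
\int_{|x|<e^t}u_3^2=\frac12\int_0^{2\pi}\left(|\partial_\theta u|^2-|\partial_tu|^2+e^{2t}u_3^2\right)d\theta .
$$
Along $t_j$ the right-hand side tends to $\pi d^2$. This proves \eqref{quant}.

Next, the one-form $\omega=u_1\,du_2-u_2\,du_1$ satisfies
$$
d(u_3\,\omega)=(3u_3^2-1)J(u)\,dx_1\wedge dx_2,\qquad d\Big(\frac{\omega}{1+u_3}\Big)=J(u)\,dx_1\wedge dx_2,
$$
where the second identity holds on $\{u\neq-\ez\}$. We apply Stokes' theorem on the discs $|x|<e^{t_j}$. The first identity gives $4\pi Q(u)=3\int u_3^2J(u)$. The gradient bound then follows from $|J|\leq\frac12|\nabla u|^2$ and \eqref{quant}. The second gives $Q(u)=d/2$ if $u$ omits $-\ez$. By reflection, $Q(u)=-d/2$ if $u$ omits $\ez$.

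Finally, let $u$ be radial, say about the origin. The integer $n$ in the definition equals the degree $d$. Thus $u(0)=\pm\ez$ and $v$ depends only on $r$. Then $J(v)=0$, and \eqref{pointwise} gives $Q(u)=\pm d/2$.
\end{proof}

The next lemma is a version of the construction in \cite{BC83,J84}. The assumption $d\neq0$ makes it available for both signs. We agree that $X_{d,1}=X_d$.

\begin{lemma}[Insertion of bubbles]\label{bubble}
Let $d\neq0$ and $k\geq1$, and let $u\in X_{d,k}$ be smooth. For each sign there is $u^\pm\in X_{d,k}$ such that
$$
Q(u^\pm)=Q(u)\pm k,\qquad \E(u^\pm)<\E(u)+4\pi k .
$$
\end{lemma}

\begin{proof}
The reflection $u_3\mapsto-u_3$ preserves $X_{d,k}$ and $\E$, and it reverses the sign of $Q$. So it suffices to construct $u^+$. Since $\E(u)$, $Q(u)$ and $\int u_3^2$ are finite,
$$
\int_{B_R}\Big(\frac12|\nabla u|^2-J(u)\Big)=\pi d^2\log R+O(1).
$$
Hence the integrand is positive at some point $x_0\neq0$.

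Let $z=x-x_0$. Near $x_0$ we represent $u$ by a function $w(z)$, using an orientation-preserving stereographic coordinate on $\Sp^2$ which vanishes at $u(x_0)$. Then
\begin{equation}\label{dbar}
\frac12|\nabla u|^2-J(u)=\frac{8|\partial_{\bar z}w|^2}{(1+|w|^2)^2},
\end{equation}
and so $\lambda=\partial_{\bar z}w(0)\neq0$. For small $\varepsilon>0$, let $\tilde u$ be equal to $u$ for $|z|\geq\varepsilon$, and let it be represented by
$$
\tilde w(z)=w(z)+\lambda\Big(\frac{\varepsilon^2}{z}-\bar z\Big)\qquad\text{for }|z|<\varepsilon .
$$
The added term vanishes on $|z|=\varepsilon$. Near $z=0$ the function $1/\tilde w=z/(\lambda\varepsilon^2)+O(|z|^2)$ is smooth. Thus $\tilde u$ is locally Lipschitz. In the disc $|z|\leq\varepsilon$ it takes the value $w=\infty$ exactly once, with positive Jacobian, while $u$ omits this value. Therefore $Q(\tilde u)=Q(u)+1$.

In the punctured disc we have $\partial_{\bar z}\tilde w=\partial_{\bar z}w-\lambda=O(\varepsilon)$. So the integral of \eqref{dbar} over the disc is $O(\varepsilon^4)$ for $\tilde u$, whereas it is $8\pi|\lambda|^2\varepsilon^2+O(\varepsilon^3)$ for $u$. Moreover,
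$$
|\tilde u-u|\leq2|\tilde w-w|\leq\frac{4|\lambda|\varepsilon^2}{|z|},
$$
so the potential energy changes by $O(\varepsilon^3)$. Altogether,
$$
\E(\tilde u)=\E(u)+4\pi-8\pi|\lambda|^2\varepsilon^2+O(\varepsilon^3).
$$
We obtain $u^+$ by copying this modification, according to the symmetry, to the $k$ discs centered at the points $e^{2\pi il/k}x_0$. These discs are disjoint for small $\varepsilon$.
\end{proof}

\section{Proof of the main theorems}\label{section6}

\begin{lemma}[Minimizers of the relaxed energy]\label{min}
Assume that either $d=k=1$, or $d\neq0$ and $k>2|d|$. For every $q\in\R$ the functional $F_q$ attains its minimum on $X_{d,k}$. Every minimizer $u$ is a vortex solution with $|Q(u)-q|<k$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Since $F_q\geq\E$, Lemma \ref{coer-k} or Lemma \ref{coer-1} shows that $F_q$ is bounded below. It also shows that $D$ is bounded along every minimizing sequence, after translations if $k=1$. A subsequence converges weakly in $H^1_{\rm loc}$ and almost everywhere. By Lemma \ref{lsc}, the limit lies in $X_{d,k}$ and minimizes $F_q$.

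\noindent\textbf{Step 2.} Let $u$ be any minimizer. For $\xi\in C_c^\infty(\R^2;\R^3)$ and small $s$, put $u^s=(u+s\xi)/|u+s\xi|$. The charge $Q(u^s)$ is continuous in $s$, hence constant by \eqref{integer}. If $\xi$ is invariant under
$$
\xi\longmapsto R_{-2\pi d/k}\,\xi(e^{2\pi i/k}\,\cdot\,),
$$
then $u^s\in X_{d,k}$, and so $\E(u^s)\geq\E(u)$. Thus the first variation of $\E$ at $u$ vanishes on invariant fields. The first variation is linear in $\xi$ and is unchanged by the above transformation. By averaging, it vanishes on all fields. So $u$ is a weak solution of \eqref{LL}, and it is smooth by Lemma \ref{critical}.

\noindent\textbf{Step 3.} If $Q(u)\leq q-k$, then Lemma \ref{bubble} gives
$$
F_q(u^+)=\E(u^+)+4\pi\left(q-Q(u)-k\right)<F_q(u),
$$
which is impossible. In the same way, $u^-$ excludes $Q(u)\geq q+k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first assertion is contained in Lemma \ref{min}. Letting $q\to\infty$, we obtain vortex solutions with infinitely many different values of $|Q|>|d|/2$. They are geometrically distinct, and they are non-radial by Lemma \ref{critical}.
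\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Remark \ref{rem1}]
Conjugating $u'$ changes $(d,Q)$ into $(-d,-Q)$. So we may assume $d\geq0$.

\noindent\textbf{1. The case $d=1$.} By Lemma \ref{min}, $F_q$ has a minimizer $u$ on $X_1$, and every minimizer satisfies $|Q(u)-q|<1$. Both $Q(u)$ and $q$ lie in $\frac12+\Z$, so $Q(u)=q$. Hence $\min F_q=m_1(q)$, and the two problems have the same minimizers.

In Step 2 of Lemma \ref{min} every $\xi$ is now admissible. For $\xi\cdot u=0$, the second derivative of $\E(u^s)$ at $s=0$ is the left-hand side of \eqref{stable}. So $u$ is stable. By Lemma \ref{critical} it is non-radial when $|q|\geq\frac32$.

A minimizing sequence for $m_1(q)$ is also minimizing for $F_q$. By Step 1 of Lemma \ref{min}, a translated subsequence converges weakly to a minimizer $u$, with $D$ bounded. Since $\E(u)=m_1(q)$, the convergence is strong by Lemma \ref{lsc}. Finally, a minimizer for $m_1(q')$ with $q'\neq q$ does not minimize $F_q$. This is \eqref{binding}.

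\noindent\textbf{2. The case $d=0$.} A minimizer for $m_0(q)$ is a weak solution, as in Step 2 of Lemma \ref{min}. By \eqref{quant} it has $u_3\equiv0$. Thus $u=(e^{i\phi},0)$, where $\phi$ is harmonic and $\nabla\phi\in L^2(\R^2)$. So $u$ is constant and $q=0$. Conversely, the constants on the equator attain $m_0(0)=0$.

\noindent\textbf{3. The case $d\geq2$.} Fix Lipschitz maps $U^1,\dots,U^d:B_1\to\Sp^2$, equal to $(e^{i\theta},0)$ on $\partial B_1$, whose charges add up to $q$. This is possible because each charge can be any element of $\frac12+\Z$. For large $\ell$, let $c_l=\ell e^{2\pi il/d}$, let $\theta_l$ be the polar angle about $c_l$, and let $\phi=\sum_{l=1}^d\theta_l$. Define
$$
u=R_{\phi-\theta_l}U^l(\cdot-c_l)\quad\text{in }B_1(c_l),\qquad u=(e^{i\phi},0)\quad\text{elsewhere}.
$$
Then $u\in X_d$. The discs $B_{\ell/d}(c_l)$ are disjoint, and in each of them $\nabla(\phi-\theta_l)=O(1/\ell)$. Hence $Q(u)\to q$ as $\ell\to\infty$, and so $Q(u)=q$ for large $\ell$.

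In the rest of $B_{2\ell}$ we have $\nabla\phi=O(1/\ell)$, so that $\int_{B_{2\ell}}e(u)=\pi d\log\ell+O(1)$. For $r>2\ell$ we have $\nabla\phi=d\,\nabla\theta+O(\ell/r^2)$. Therefore
$$
\E(u)=-\pi(d^2-d)\log\ell+O(1)\to-\infty .
$$
This completes the proof.
\end{proof}

\end{document}
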